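\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OP}{O_{\mathbb{P}}}
\newcommand{\bo}{\bar\omega}
\newcommand{\bu}{\bar u}
\newcommand{\vs}{\varsigma}
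\allowdisplaybreaks

\begin{document}

\title[Point vortices and no-slip walls]{Point vortex approximation of the stochastic 2D Navier--Stokes equation with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the 2-dimensional Navier--Stokes equation with transport noise and the no-slip boundary condition, in a smooth bounded domain, from a system of point vortices. The vortices have both signs and interact through the exact Biot--Savart kernel. They are driven by individual noise and by an environmental noise supported inside the domain, and they are created on the wall at a rate proportional to the slip velocity that they induce. We prove convergence at an algebraic rate, for every viscosity and on every finite time interval. Without environmental noise and for $H^3$ data, $O(N)$ vortices give an error $O(N^{-a})$ for any $a<1/2$. No configuration of $O(N)$ vortices can exceed the exponent $1/2$.
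\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and main results}
This paper gives a quantitative derivation from point vortices of the stochastic 2-dimensional Navier--Stokes equation with a no-slip wall:
\begin{equation}\label{ns}
\dd\omega=(\nu\Delta\omega-u\cdot\nabla\omega)\,\dd t-\sum_{k=1}^d\sigma_k\cdot\nabla\omega\circ\dd W^k_t\ \text{ in }D,\qquad u=K\omega,\qquad u=0\ \text{ on }\partial D .
\end{equation}
Here $D\subset\mathbb R^2$ is a smooth bounded domain, possibly with holes, and $\nu>0$. The $W^k$ are independent Brownian motions, and the $\sigma_k$ are smooth divergence-free fields with compact support in $D$. The Biot--Savart operator $K$ sends $\omega$ to the divergence-free field with curl $\omega$ that is tangent to $\partial D$ and has no circulation around the holes. Its kernel $K(x,y)$ has a singularity of order $|x-y|^{-1}$.

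The particle system consists at time $t$ of $n(t)$ vortices, with positions $X_i(t)\in\bar D$ and circulations $\xi_i/N$, where $\xi_i=\pm1$ and $\sum_i\xi_i=0$. They move according to
\begin{equation}\label{ps}
\dd X_i=b_i\,\dd t+\sqrt{2\nu}\,\dd B_i+\sum_{k=1}^d\sigma_k(X_i)\circ\dd W^k-\bn(X_i)\,\dd\ell_i,\qquad b_i=\frac1N\sum_{j\ne i}\xi_jK(X_i,X_j).
\end{equation}
The $B_i$ are independent planar Brownian motions, $\bn$ is the outer normal, and the boundary local time $\ell_i$ reflects $X_i$ at the wall. As usual, a vortex does not act on itself. With $\bt$ the unit tangent, the vorticity, velocity and slip of the system are
\[
\omega^N_t=\frac1N\sum_{i\le n(t)}\xi_i\delta_{X_i(t)},\qquad u^N_t=K\omega^N_t,\qquad \gamma^N_t=u^N_t\cdot\bt\ \text{ on }\partial D .
\]
The slip has mean zero. New vortices are created by the following rule, in which $\lambda\ge1$ is a parameter.
\begin{itemize}
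\item[(C)] At rate $\frac12\lambda N\|\gamma^N_t\|_{L^1(\partial D)}$, one positive and one negative vortex are placed on $\partial D$. Their positions are independent, with densities proportional to the negative part and to the positive part of $\gamma^N_t$, respectively.
\end{itemize}
Thus each point of the wall emits vortices that oppose the slip at that point. Neither \eqref{ps} nor (C) contains a cutoff or refers to the solution of \eqref{ns}.

Without a boundary, the mean-field limit of point vortices is well understood. It was proved by Osada \cite{Osa} and by Fournier, Hauray and Mischler \cite{FHM}, and Jabin and Wang \cite{JW} obtained a rate by the relative entropy method. Later refinements include \cite{GLM,Wan,FW}, and vortex blobs were treated in \cite{Goo,Lon}. For environmental noise, we mention \cite{CF} for Lipschitz kernels and \cite{Ros} for the stochastic Euler equation. Our starting point is the work of Shao and Zhao \cite{SZ}, who obtained a rate for the equation in \eqref{ns} on the torus.

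A wall changes the nature of the problem. It produces vorticity, and the amount produced is an unknown of the equation. Feng and Wang \cite{FW} point to this as an obstacle to extending the theory to bounded domains. The idea that the wall emits the vorticity needed to cancel the slip is due to Lighthill \cite{Lig}, and it underlies the algorithm of Chorin \cite{Cho}. A vorticity flux proportional to the slip is used in computations in \cite{KLP}. Rule (C) is a continuous-time particle form of these ideas.

The closest rigorous results are of three kinds. First, Benfatto and Pulvirenti \cite{BP} and Ying \cite{Yin1,Yin2} proved convergence of time-splitting schemes with creation. These schemes act on continuum vorticities. Second, Jourdain and M\'el\'eard \cite{JM} and Grotto, Luongo and Maurelli \cite{GLMa} proved mean-field limits for reflected particles born on the wall. There the interaction is regularized and the vorticity flux is prescribed. Third, \cite{BRV,CI} give probabilistic representations of a given no-slip solution. To our knowledge, no mean-field limit was known for unregularized point vortices with a no-slip wall, with or without environmental noise.

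We write $Y_N=\OP(c_N)$ if the family $(Y_N/c_N)$ is tight. Our first result concerns \eqref{ns} with any bounded initial vorticity of mean zero. The initial velocity is allowed to slip.

\begin{theorem}\label{thm1}
Let Assumption \ref{ass} hold, and let $\lambda=N^a$ with $0<a<1/7$. Then the particle system and equation \eqref{ns} are well posed. For all $1\le p<2$ and $\varphi\in C_c^\infty(D)$,
\[
\|u^N-u\|_{L^2(0,T;L^p(D))}+\sup_{t\le T}|\la\omega^N_t-\omega_t,\varphi\ra|=\OP(N^{-a/2}).
\]
\end{theorem}

For the classical Navier--Stokes equation, we reach every exponent below the optimal one.

\begin{theorem}\label{thm2}
Let Assumption \ref{ass} hold with all $\sigma_k=0$ and $u_0=K\omega_0\in H^3(D)\cap H^1_0(D)$. Let $\lambda=N^a$ with $0<a<1/2$, and let $1\le p<2$. There is a constant $C$ such that, with probability tending to one,
\[
\sup_{t\le T}\|u^N_t-u_t\|_{L^p(D)}\le CN^{-a}\qquad\text{and}\qquad n(T)\le CN .
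\]
\end{theorem}

In this case chaos also propagates along trajectories.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm2}, define independent reflected diffusions $Y_i$, $i\le n(0)$, by
\[
\dd Y_i=u_t(Y_i)\,\dd t+\sqrt{2\nu}\,\dd B_i-\bn(Y_i)\,\dd\ell_i',\qquad Y_i(0)=X_i(0).
\]
Then $\max_{i\le n(0)}\sup_{t\le T}|X_i(t)-Y_i(t)|=\OP(N^{-a+\eps})$ for every $\eps>0$.
\end{corollary}

\begin{remark}\label{rem}
\textup{(i)} The condition $p<2$ is necessary, because $u^N\notin L^2$.

\textup{(ii)} In the setting of Theorem \ref{thm2}, every combination $m$ of $n$ Dirac masses satisfies $\|Km-u_0\|_{L^1}\ge cn^{-1/2}$. Indeed, $\omega_0$ is continuous, so it is bounded below by a positive constant on some square. Cut this square into $\lceil\sqrt{2n}\,\rceil^2$ equal cells. At least half of the open cells contain no atom. Let $\varphi$ be the distance to the cell boundary on those cells, and zero elsewhere. Then
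\[
cn^{-1/2}\le\la\omega_0-m,\varphi\ra=\int_D(u_0-Km)\cdot\nabla^\perp\varphi\le\|Km-u_0\|_{L^1}.
\]

\textup{(iii)} We do not claim that the rate in Theorem \ref{thm1} is optimal. Our proof also uses that the $\sigma_k$ vanish near the wall.
\end{remark}

\subsection{Methodology and difficulties}
For fixed $\lambda$, the mean-field equation of the particle system is
\begin{equation}\label{mf}
\dd\bo=(\nu\Delta\bo-\bu\cdot\nabla\bo)\,\dd t-\sum_k\sigma_k\cdot\nabla\bo\circ\dd W^k,\qquad \bu=K\bo,\qquad \nu\partial_\bn\bo=-\lambda\,\bu\cdot\bt\ \text{ on }\partial D,
\end{equation}
with $\bo_0=\omega_0$. We compare the particles with \eqref{mf}, and then \eqref{mf} with \eqref{ns}. There are three main difficulties.

The first is that $\lambda$ must tend to infinity, while a direct Gronwall argument costs a factor $e^{C\lambda T}$. We use the fact that the map from a vorticity to its slip is an orthogonal projection in the dual of $H^1(D)/\mathbb R$. Diffusion and creation together therefore generate a self-adjoint contraction semigroup, whose smoothing estimates are uniform in $\lambda$. These estimates survive the change of variables that removes the environmental noise.

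The second is the singular interaction. The relative entropy method of \cite{JW,SZ} does not apply as it stands, since the number of vortices varies and they are born on a curve at a singular rate. We use a pathwise argument instead. It\^o's formula for $|X_i-X_j|$ controls $\int|X_i-X_j|^{-1}\dd t$. Fournier and Jourdain \cite{FJ} used this mechanism, in expectation, for the Keller--Segel system. We apply it on time intervals of length $1/N$, during which each vortex meets few others. It then needs no smallness condition and is insensitive to signs and births.

The third is a feedback: fluctuations of the slip create vortices, and these increase the fluctuations. In the spirit of Da Prato and Debussche \cite{DD}, we split the error into a rough part and a part of finite energy. The velocity of the rough part is bounded pointwise by duality and concentration, and the other part by an energy estimate. These bounds control the creation rate, which in turn controls the local number of vortices.

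\medskip
\noindent\textbf{Organization of the paper:}
Section \ref{s2} contains the assumptions, auxiliary results and definitions. Section \ref{s3} states the estimates for \eqref{mf} and treats the backward problem. Section \ref{s4} proves the main results. The estimates for \eqref{mf} are proved in Section \ref{s5}, and the particle system is constructed in Appendix \ref{app}.

\medskip
\noindent\textbf{Notations:}
\begin{enumerate}
\item We set $\nabla^\perp=(\partial_2,-\partial_1)$, $\bt=(-\bn_2,\bn_1)$ and $\cL_k=\sigma_k\cdot\nabla$. Arc length on $\partial D$ is $\dd S$.
\item The norm of $L^p(D)$ is $\|\cdot\|_p$, and $L^q_tE$ stands for $L^q(0,T;E)$. A function or measure is \emph{neutral} if its integral is zero.
\item The symbol $\lesssim$ hides a constant that does not depend on $N$ or $\lambda$.
\end{enumerate}

\section{Preliminary}\label{s2}
\subsection{Assumptions}
We fix $\nu,T>0$.

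\begin{assumption}\label{ass}
\begin{enumerate}
\item The open set $D$ is bounded and connected, with $C^\infty$ boundary.
\item The fields $\sigma_1,\dots,\sigma_d\in C_c^\infty(D;\mathbb R^2)$ are divergence free.
\item The function $\omega_0\in L^\infty(D)$ is neutral, and $m_0=\frac12\|\omega_0\|_1>0$.
\item At time zero there are $\lfloor m_0N\rfloor$ vortices of each sign $\pm$, at independent positions with densities $\omega_0^\pm/m_0$. These positions, the $B_i$, the $W^k$ and the Poisson measure that drives \textup{(C)} are mutually independent.
\end{enumerate}
\end{assumption}

We let $(\mathcal F_t)$ be the normal filtration generated by these data. Let $(\mathcal G_t)$ be its initial enlargement by $\mathcal F^W_T=\sigma(W^k_s:s\le T,\ k\le d)$. By independence, the $B_i$ and the Poisson measure keep their characteristics in $(\mathcal G_t)$.

\subsection{Function spaces}
Let $V=H^1(D)/\mathbb R$ with $(\varphi,\psi)_V=\int_D\nabla\varphi\cdot\nabla\psi$. Let $V_0\subset V$ consist of the functions that are constant on each component of $\partial D$. We write $\Pi$ for the orthogonal projection onto $V_0$, and $\HH=1-\Pi$. The function $\HH\varphi$ is harmonic, and $\HH$ is bounded on each $H^j/\mathbb R$, $j\ge1$. We also use
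\[
V_{00}=\{\varphi\in H^2(D)/\mathbb R:\ \nabla\varphi=0\text{ on }\partial D\},\qquad \|\varphi\|_{V_{00}}=\|\Delta\varphi\|_2 .
\]
The space $\nabla^\perp V_{00}$ consists of the divergence-free fields in $H^1_0$, and $V_{00}$ is dense in $V_0$.

Let $J:V^*\to V$ be the Riesz map and $\|f\|_{-1}=\|Jf\|_V$. For neutral $f\in L^2$, the function $Jf$ solves $-\Delta Jf=f$ with the Neumann condition. The stream function is $Gf=\Pi Jf$, and $Kf=\nabla^\perp Gf$. In terms of kernels,
\[
G(x,y)=G_D(x,y)+\sum_{k,l}c_{kl}h_k(x)h_l(y),\qquad K(x,y)=\nabla_x^\perp G(x,y).
\]
Here $G_D$ is the Dirichlet Green function, the $h_k$ are the harmonic measures of the boundaries of the holes, and $(c_{kl})$ is the inverse of the matrix $((h_k,h_l)_V)$. Elliptic regularity and the Ladyzhenskaya inequality give
\begin{equation}\label{ell}
\|Kf\|_2=\|f\|_{V_0^*}\le\|f\|_{-1},\qquad \|Kf\|_{H^1}+\|\nabla Jf\|_{H^1}\lesssim\|f\|_2,\qquad \|g\|_4^2\lesssim\|g\|_2\|g\|_{H^1}.
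\end{equation}
Green's formula reads
\begin{equation}\label{green}
\la f,\varphi\ra=\int_DKf\cdot\nabla^\perp\varphi+\int_{\partial D}(Kf\cdot\bt)\varphi\,\dd S .
\end{equation}
The first integral equals $\la f,\Pi\varphi\ra$. We obtain the basic identity
\begin{equation}\label{slip}
\int_{\partial D}(Kf\cdot\bt)\varphi\,\dd S=\la f,\HH\varphi\ra .
\end{equation}
By mollification, it also holds for neutral combinations of Dirac masses in $D$. It shows that the slip has mean zero, and that $Kf=0$ on $\partial D$ if and only if $\HH Jf=0$.

We use the $H^2$ regularity of the Stokes problem \cite[Chapter I]{Tem} in the following form. For each $\psi\in V_0$ there is a unique $\Upsilon\in V_{00}\cap H^3$ with
\begin{equation}\label{stokes}
-\Pi\Delta\Upsilon=\psi,\qquad\text{and}\qquad \|\nabla\Upsilon\|_{H^2}\lesssim\|\psi\|_V .
\end{equation}

For neutral $f,g$, set $\cN(f,g;\Phi)=\int_Df\,Kg\cdot\nabla\Phi$.

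\begin{lemma}\label{tri}
For neutral $f,g\in L^2$ and $\Phi\in H^2$, we have $|\cN(f,g;\Phi)|\le\|f\|_2\|Kg\|_4\|\nabla\Phi\|_4$ and
\begin{equation}\label{rey}
\cN(f,f;\Phi)=\int_DKf\otimes Kf:\nabla\nabla^\perp\Phi+\frac12\int_{\partial D}|Kf|^2\,\partial_{\bt}\Phi\,\dd S .
\end{equation}
If in addition $f\in L^4$, then
\begin{equation}\label{tri2}
|\cN(f,g;\Phi)|+|\cN(g,f;\Phi)|+|\cN(f,f;\Phi)|\lesssim\|Kf\|_\infty\big(\|g\|_2+\|Kf\|_\infty\big)\|\nabla\Phi\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. With $v=Kf$, we have $f(-v_2,v_1)=\nabla\cdot(v\otimes v)-\frac12\nabla|v|^2$. Testing this identity with $\nabla^\perp\Phi$ gives \eqref{rey}. For the first term of \eqref{tri2}, apply \eqref{green} with $\varphi=Kg\cdot\nabla\Phi$. The $W^{1,1}$ norm of this function controls its trace in $L^1(\partial D)$ and is at most $C\|g\|_2\|\nabla\Phi\|_{H^1}$. The second term is bounded by H\"older's inequality, and the third by \eqref{rey}.
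\end{proof}

\subsection{Kernel estimates}
The classical Green function bounds $|K|\lesssim|x-y|^{-1}$ and $|\nabla_{x,y}K|\lesssim|x-y|^{-2}$ imply
\begin{equation}\label{K1}
|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\lesssim\frac{|y-y'|}{|x-y||x-y'|}.
\end{equation}
Consequently,
\begin{equation}\label{K2}
\|Kf\|_\infty^2\lesssim\|f\|_1\|f\|_\infty,\qquad |Kf(x)-Kf(y)|\lesssim\|f\|_\infty|x-y|\log\big(e+|x-y|^{-1}\big).
\end{equation}
Since the Poisson kernel has mass one, we also have
\begin{equation}\label{K3}
\sup_{y}\int_{\partial D}|K(x,y)|\,\dd S(x)<\infty .
\end{equation}

Let $P_t$ be the semigroup of $\nu\Delta$ with the Neumann condition. For $t\le T+1$ and $j\le2$, its symmetric kernel satisfies the Gaussian bounds (see \cite{GM})
\begin{equation}\label{heat}
|\nabla_y^jP_t(x,y)|\lesssim t^{-1-j/2}e^{-c|x-y|^2/t},\qquad P_t(x,y)\ge c/t\quad\text{if }|x-y|\le c\sqrt t .
\end{equation}
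The lower bound follows from the upper bounds and $P_t1=1$. From now on,
\[
\delta=N^{-1/2},\qquad P=P_{\delta^2},\qquad k_x=P[K(x,\cdot)] .
\]
Thus $KPm(x)=\la m,k_x\ra$ for a measure $m$. This smoothing is used only in the proofs. From \eqref{K1}, \eqref{heat} and $P=P_{\delta^2/2}P_{\delta^2/2}$, we get, for $j\le3$,
\begin{equation}\label{kx}
|k_x(y)|\lesssim\frac1{|x-y|+\delta},\quad |K(x,y)-k_x(y)|\lesssim\frac{\delta}{|x-y|(|x-y|+\delta)},\quad \|k_x\|_{H^j}\lesssim\delta^{-j}\sqrt{\log N}.
\end{equation}
For a neutral measure $m$, the bound \eqref{heat} and the spectral gap give
\begin{equation}\label{Pm}
\|Pm\|_{-1}^2=2\nu\int_{\delta^2}^\infty\|P_sm\|_2^2\,\dd s\lesssim\|m\|_{TV}^2\log N .
\end{equation}

\begin{lemma}\label{mor}
Let $m\ge0$ be a measure on $\bar D$ with $m(B(x,\delta))\le\Theta\delta^2$ for all $x$. Then, for $r\ge\delta$,
\[
\int\frac{m(\dd y)}{|x-y|+\delta}\lesssim\Theta,\qquad \int\frac{m(\dd y)}{(|x-y|+\delta)^2}\lesssim\Theta\log N,\qquad \int e^{-c|x-y|^2/r^2}m(\dd y)\lesssim\Theta r^2,
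\]
and
\begin{equation}\label{amal}
\int f^2\,\dd m\lesssim\Theta\big(\|f\|_2^2+\delta^4\|f\|_{H^2}^2\big).
\end{equation}
The hypothesis holds with $\Theta=C\|Pm\|_\infty$.
\end{lemma}

\begin{proof}
By covering, $m(B(x,r))\lesssim\Theta r^2$ for $r\ge\delta$. Summing over dyadic annuli gives the first three bounds. For \eqref{amal}, extend $f$ to $\mathbb R^2$ by an operator bounded on both $L^2$ and $H^2$. Then sum the inequality $\sup_Qf^2\lesssim\delta^{-2}\|f\|_{L^2(Q)}^2+\delta^2\|\nabla^2f\|_{L^2(Q)}^2$ over a grid of squares $Q$ of side $\delta$. The last assertion follows from the lower bound in \eqref{heat}.
\end{proof}

\subsection{Environmental noise and martingales}\label{s24}
Let $\Psi_t$ be the stochastic flow of $\sum_k\sigma_k\circ\dd W^k$, and set $\Psi_{s,t}=\Psi_t\circ\Psi_s^{-1}$. These maps preserve area and equal the identity on a fixed neighbourhood of $\partial D$. For each $\alpha<1/2$, the sum $[\Psi]_\alpha$ of the norms of $\Psi$ and $\Psi^{-1}$ in $C^\alpha([0,T];C^5(\bar D))$ is almost surely finite \cite{Kun}.

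For smooth $\varphi$, the process $\chi_t=\varphi\circ\Psi_t^{-1}$ solves $\dd\chi=-\sum_k\cL_k\chi\circ\dd W^k$. By It\^o's product rule, testing an equation with $\chi_t$ removes its transport noise, and testing the resulting equation with $\varphi\circ\Psi_t$ restores it. This standard transformation \cite{Kun} does not affect boundary conditions here.

We call $(\varphi_s)$ \emph{admissible} if it is $\mathcal F^W_T$-measurable, if $\partial_\bn\varphi_s=0$, and if $(s,x)\mapsto\varphi_s(\Psi_s(x))$ is $C^{1,2}$ up to the boundary. We then write
\[
\cD\varphi_s=[\partial_s(\varphi_s\circ\Psi_s)]\circ\Psi_s^{-1}.
\]

The next lemma shows that the noise is of lower order in our energy estimates.

\begin{lemma}\label{noise}
Let $\|\cdot\|_*$ be the norm of $V^*$, $V_0^*$ or $V_{00}^*$. For neutral $f\in H^1$,
\[
\|\cL_kf\|_*^2+(\cL_k^2f,f)_*\lesssim
\begin{cases}\|f\|_2\|f\|_*&\text{for }V^*\text{ and }V_0^*,\\ \|Kf\|_2\|f\|_*&\text{for }V_{00}^* .\end{cases}
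\]
In the last case the bound extends to neutral $f\in L^2$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the Riesz representative of $f$. Then $(-\Delta)^j\Phi=f$ in $D$, with $j=1$ in the first two cases and $j=2$ in the last. The commutator $[\cL_k,\Delta^j]$ has order $2j$ and compactly supported coefficients. Hence the representative of $\cL_kf$ is $\cL_k\Phi+\varrho$, where $\varrho$ has norm at most $C\|f\|_*$. Since $\la\cL_k^2f,\Phi\ra=-\la\cL_kf,\cL_k\Phi\ra$, the left-hand side equals $\la\cL_kf,\varrho\ra=-\la f,\cL_k\varrho\ra$. We conclude by the Cauchy--Schwarz inequality, after using \eqref{green} in the last case. The extension to $L^2$ follows by density.
\end{proof}

We need two martingale estimates. The first is the Bernstein--Freedman inequality (see \cite{vdG}). If $\cM$ is a local martingale starting at zero with jumps bounded by $c$, then
\[
\mathbb P\big(\exists t:\ |\cM_t|\ge x,\ \la\cM\ra_t\le y\big)\le2\exp\Big(-\frac{x^2}{2(y+cx)}\Big).
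\]
In particular, for $L\ge1$,
\begin{equation}\label{free}
\mathbb P\big(\exists t:\ |\cM_t|\ge L(\sqrt y+c),\ \la\cM\ra_t\le y\big)\le2e^{-L/4}.
\end{equation}
This includes sums of independent centred variables. The second estimate is a form of Lenglart's inequality.

\begin{lemma}\label{gron}
Let $X,Y,g,H$ be nonnegative adapted processes depending on a parameter. Suppose that $X$ is a semimartingale and that $\dd X+Y\dd t\le(gX+H)\dd t+\dd\cM$ for a local martingale $\cM$. If $\int_0^Tg=\OP(1)$ and $X_0+\int_0^TH=\OP(c)$, then $\sup_{t\le T}X_t+\int_0^TY=\OP(c)$.
\end{lemma}

\begin{proof}
Multiplying by $\exp(-\int_0^tg)$ reduces the claim to $g=0$. Take $\cM_0=0$, and stop when $X_0+\int_0^tH$ reaches $y$. On $\{X_0<y\}$, the stopped process $X+\int Y$ is dominated by the nonnegative local martingale $y+\cM$. Hence it exceeds $x$ with probability at most $y/x$.
\end{proof}

\subsection{Definitions of solutions}

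\begin{definition}\label{defns}
A solution of \eqref{ns} is an adapted neutral process $\omega\in L^2_tL^2$, continuous in $V_{00}^*$, such that $u=K\omega\in L^\infty_tL^2\cap L^2_tH^1_0$ almost surely and, for all $\varphi\in V_{00}$,
\begin{equation}\label{weak}
\la\omega_t-\omega_0,\varphi\ra=\int_0^t\Big\la\omega,\nu\Delta\varphi+u\cdot\nabla\varphi+\frac12\sum_k\cL_k^2\varphi\Big\ra\dd s+\sum_k\int_0^t\la\omega,\cL_k\varphi\ra\,\dd W^k .
\end{equation}
\end{definition}

This is the usual weak form of the velocity equation, with test field $\nabla^\perp\varphi$. When all $\sigma_k$ vanish, $u$ is the Leray solution.

\begin{definition}
A solution of \eqref{mf} is an adapted neutral process $\bo\in C_tL^2\cap L^2_tH^1$, with $\bo_0=\omega_0$, such that for all $\varphi\in V$,
\begin{equation}\label{weakmf}
\dd\la\bo,\varphi\ra=\big[-\nu(\bo,\varphi)_V-\lambda\la\bo,\HH\varphi\ra+\cN(\bo,\bo;\varphi)\big]\dd t+\sum_k\la\bo,\cL_k\varphi\ra\circ\dd W^k .
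\end{equation}
The It\^o correction of the last term is $-\frac12\sum_k\la\cL_k\bo,\cL_k\varphi\ra\,\dd t$.
\end{definition}

\section{The mean-field equation and the backward problem}\label{s3}
\subsection{Well-posedness and estimates}
The particle estimates depend on the size of the wall flux and of the velocity in \eqref{mf}. We measure them by
\[
\Gamma_\lambda=\lambda\|\bu\|_{L^2_tL^\infty(\partial D)},\qquad U_\lambda=\sup_{t\le T}\|\bu_t\|_\infty .
\]
The next two propositions are proved in Section \ref{s5}. In them, $\OP$ refers to the parameter $\lambda\ge1$.

\begin{proposition}\label{p1}
Equations \eqref{ns} and \eqref{mf} have unique solutions. For all $2\le q<\infty$ and $\eps>0$,
\begin{gather}
\int_0^T\big(\|\bo\|_2^2+\|\bu\|_4^4\big)\dd t=\OP(1),\qquad \sup_{t\le T}\|\bo_t\|_q\le C_q(1+\Gamma_\lambda),\label{e1}\\
\Gamma_\lambda=\OP(\lambda^{1+\eps}),\qquad U_\lambda=\OP(\lambda^{1/2+\eps}),\label{e2}\\
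\|\bu-u\|_{L^2_tL^2}+\sup_{t\le T}\|\bo_t-\omega_t\|_{V_{00}^*}=\OP(\lambda^{-1/2}).\label{e3}
\end{gather}
\end{proposition}

\begin{proposition}\label{p2}
Suppose that all $\sigma_k=0$ and $u_0\in H^3\cap H^1_0$. Then $u\in L^2_tH^3$ and, for all $\eps>0$,
\[
\|\bu-u\|_{L^\infty_tL^2}+\|\bu-u\|_{L^2_tH^1}\lesssim\lambda^{-1},\qquad \lambda\|\bu-u\|_{L^2_tL^\infty}+\Gamma_\lambda+U_\lambda\le C_\eps\lambda^\eps .
\]
\end{proposition}

\subsection{The backward problem}
By \eqref{slip}, diffusion and creation act on test functions through the operator
\[
A=-\nu\Delta+\lambda\HH,\qquad \operatorname{Dom}A=\{\varphi\in H^3/\mathbb R:\ \partial_\bn\varphi=0\}.
\]

\begin{lemma}\label{Aell}
The operator $A$ is self-adjoint on $V$, and $A\ge c>0$. Uniformly in $\lambda$,
\begin{equation}\label{A1}
\|A^{-1/2}\varphi\|_V\lesssim\|\varphi\|_2\quad(\varphi\in V),\qquad \|\nabla\varphi\|_{H^2}+\lambda\|\HH\varphi\|_V\lesssim\|A\varphi\|_V\quad(\varphi\in\operatorname{Dom}A).
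\end{equation}
\end{lemma}

\begin{proof}
The Neumann operator $A_0=-\Delta$ is self-adjoint on $V$ with domain $\operatorname{Dom}A$, and it has a spectral gap. Since $\HH$ is an orthogonal projection, $A$ is self-adjoint and $A\ge\nu A_0$. Therefore $(A^{-1}\varphi,\varphi)_V\le\nu^{-1}(A_0^{-1}\varphi,\varphi)_V\le\nu^{-1}\|\varphi\|_2^2$.

Now let $f=A\varphi$, and let $\Upsilon$ solve \eqref{stokes} with $\psi=\nu^{-1}\Pi f$. Since $\HH\Upsilon=0$, the function $\chi=A(\varphi-\Upsilon)=f+\nu\Delta\Upsilon$ satisfies $\Pi\chi=0$ and $\|\chi\|_V\lesssim\|f\|_V$. Hence
\[
\lambda\|\HH\varphi\|_V^2\le(A(\varphi-\Upsilon),\varphi-\Upsilon)_V=(\chi,\HH\varphi)_V .
\]
This bounds $\lambda\|\HH\varphi\|_V$, and then $\|\Delta\varphi\|_V$, by $C\|f\|_V$. Regularity for the Neumann problem finishes the proof.
\end{proof}

We treat the two components of $k_x$ separately, without further mention.

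\begin{lemma}\label{back}
Let $\frac14\le\alpha<\frac12$, $\lambda\le N$, $t\in(0,T]$ and $x\in\bar D$. There is an admissible $(\varphi_s)_{s\le t}$ with $\cD\varphi_s=A\varphi_s$ modulo constants and $\varphi_t=k_x$. On the event $\{[\Psi]_\alpha\le\Lambda\}$, it satisfies
\begin{gather}
\|\nabla\varphi_s\|_{H^j}\le C_\Lambda\,\delta^{2\alpha-1}\sqrt{\log N}\,(\delta^2+t-s)^{-(j+1)/2},\qquad j=0,1,2,\label{b1}\\
\|\nabla(\varphi_s-k_x)\|_{H^1}\le C_\Lambda N^3(t-s)^{1/4}.\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
Constants may depend on $\Lambda$ and $\alpha$. For $0\le r\le t$, put $T_rf=f\circ\Psi_{t-r,t}$ and
\[
A(r)=T_r^{-1}AT_r=-\nu\nabla\cdot(g_r\nabla)+\lambda\HH_r .
\]
The matrix $g_r$ is uniformly elliptic, equals the identity near $\partial D$, and is $\alpha$-H\"older in $r$ with values in $C^2$. The function $\HH_rf$ minimizes $\int\nabla h\cdot g_r\nabla h$ over $h\in f+V_0$. Subtracting the Euler--Lagrange equations gives $\|(\HH_r-\HH_{r'})f\|_V\lesssim|r-r'|^\alpha\|\HH f\|_V$. All $A(r)$ have the same domain, and $\HH T_r=\HH$. So Lemma \ref{Aell} gives, in operator norm on $V$,
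\[
\|(A(r)-A(r'))A(r'')^{-1}\|\lesssim|r-r'|^\alpha,\qquad \|(z+A(r))^{-1}\|\lesssim(1+|z|)^{-1}\quad(\operatorname{Re}z\ge0).
\]
Under these hypotheses, the theorem of Sobolevskii and Tanabe \cite[Chapter 5, Theorem 6.1]{Paz} provides an evolution system $\mathcal U$ for $f'+A(r)f=0$, with
\begin{equation}\label{ST}
\|\mathcal U(r,r')\|+(r-r')\|A(r)\mathcal U(r,r')\|+\|A(r)\mathcal U(r,r')A(r')^{-1}\|\le C .
\end{equation}
The constant depends only on $T$, $\alpha$ and the constants in the hypotheses. In particular it does not depend on $\lambda$.

Set $f_r=\mathcal U(r,0)k_x$ and $\varphi_s=T_{t-s}f_{t-s}$. Then $\cD\varphi_s=A\varphi_s$. For $j=0,1$, the spectral theorem gives
\[
\|A^je^{-rA}k_x\|_V\lesssim\sqrt{\log N}\,(\delta^2+r)^{-j-1/2}.
\]
Here we use \eqref{kx} when $r\le\delta^2$, and also the first bound in \eqref{A1} when $r>\delta^2$. Since $A(0)=A$, Duhamel's formula yields
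\[
\|f_r-e^{-rA}k_x\|_V\lesssim\int_0^r\rho^\alpha\|Ae^{-\rho A}k_x\|_V\,\dd\rho\lesssim\delta^{2\alpha-1}\sqrt{\log N}.
\]
This proves \eqref{b1} for $j=0$. By \eqref{ST}, $\|A(r)f_r\|_V\lesssim\min\{r^{-1}\|f_{r/2}\|_V,\|Ak_x\|_V\}$. With \eqref{A1} this gives the case $j=2$, and the case $j=1$ follows by interpolation.

The map $r\mapsto f_r$ is Lipschitz in $V$ and bounded in $H^3/\mathbb R$, in both cases with constant $C\|Ak_x\|_V\lesssim N^2$. It is therefore $\frac12$-H\"older in $H^2/\mathbb R$. Since $\|k_x\|_{C^3}\lesssim N^3$, we obtain \eqref{b2}.

Finally, $\HH_rf_r$ is H\"older in $r$ with values in $V$, and bounded in $H^3/\mathbb R$. Its neutral representative is thus H\"older continuous on $[0,t]\times\bar D$. Schauder theory for the Neumann problem \cite[Chapter IV, Theorem 5.3]{LSU}, with $\lambda\HH_rf_r$ as a source term, shows that $f\in C^{1,2}$.
\end{proof}

\section{Quantitative convergence}\label{s4}
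\subsection{Stochastic point vortex model with creation}
The following result is proved in Appendix \ref{app}.

\begin{proposition}\label{wp}
The system \eqref{ps}, \textup{(C)} has a unique global solution. Almost surely, only finitely many vortices are born in $[0,T]$ and no two vortices collide. At almost every time, no vortex lies on $\partial D$.
\end{proposition}

Quantities attached to a vortex are set to zero before its birth. The unsigned empirical measure and the creation intensity are
\[
\mu_t=\frac1N\sum_{i\le n(t)}\delta_{X_i(t)},\qquad \beta_t=\lambda|\gamma^N_t|\,\dd S .
\]
By the It\^o--Wentzell formula, the equation for $\Psi_t^{-1}(X_i(t))$ contains no integral against $W$. This process is therefore a $(\mathcal G_t)$-semimartingale. For admissible $\varphi$, It\^o's formula, rule (C) and \eqref{slip} give
\begin{align}
\dd\la\omega^N,\varphi\ra&=\Big[\la\omega^N,(\cD-A)\varphi\ra+\frac1N\sum_i\xi_ib_i\cdot\nabla\varphi(X_i)\Big]\dd t+\dd\cM^c(\varphi)+\dd\cM^b(\varphi),\label{ito1}\\
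\dd\la\mu,\varphi\ra&=\Big[\la\mu,(\cD+\nu\Delta)\varphi\ra+\frac1N\sum_ib_i\cdot\nabla\varphi(X_i)+\la\beta,\varphi\ra\Big]\dd t+\dd\widetilde\cM^c(\varphi)+\dd\widetilde\cM^b(\varphi).\label{ito2}
\end{align}
Here $\dd\cM^c(\varphi)=\frac{\sqrt{2\nu}}N\sum_i\xi_i\nabla\varphi(X_i)\cdot\dd B_i$. The process $\cM^b(\varphi)$ is the compensated sum of the jumps $\frac1N(\varphi(y^+)-\varphi(y^-))$, where $y^\pm$ are the positions of a new pair. A tilde means that all signs are replaced by $+$. These processes are $(\mathcal G_t)$-local martingales. With or without the tilde,
\begin{equation}\label{qv}
\dd\la\cM^c(\varphi)\ra=\frac{2\nu}N\la\mu,|\nabla\varphi|^2\ra\,\dd t,\qquad \dd\la\cM^b(\varphi)\ra\le\frac2N\la\beta,\varphi^2\ra\,\dd t,
\end{equation}
and the jumps of $\cM^b(\varphi)$ are at most $2\|\varphi\|_\infty/N$.

The main estimate compares the particles with \eqref{mf}.

\begin{theorem}\label{core}
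Let $\lambda,\Gamma,U\ge1$ be deterministic and depend on $N$. Suppose that $\Gamma_\lambda=\OP(\Gamma)$, that $U_\lambda=\OP(U)$, and that $(\lambda+\Gamma)\Gamma U^2\le N^{1/2-\eta}$ for some $\eta>0$ and all large $N$. Then, for $1\le p<2$ and $\eps>0$, each of the quantities
\[
\sup_{t\le T}\|u^N_t-\bu_t\|_p,\qquad \int_0^T\|u^N_t-\bu_t\|_{L^1(\partial D)}\dd t,\qquad \max_i\int_0^T|b_i-\bu_t(X_i)|\,\dd t
\]
is $\OP(\Gamma^2U^2N^{-1/2+\eps})$.
\end{theorem}

For fixed $\lambda$ we may take $\Gamma=U=1$. The particles then converge to \eqref{mf} at rate $N^{-1/2+\eps}$, with or without environmental noise. Theorem \ref{core} is proved in the rest of this section.

\subsection{Decomposition of the error}
Fix $0<\eps<\eta/16$, let $N$ be large, and set
\begin{equation}\label{par}
L=N^\eps,\qquad \alpha=\tfrac12-\eps,\qquad M=L\Gamma,\qquad \Theta=L^4\Gamma U^2,\qquad \kappa=L^6M\Theta\delta=L^{11}\Gamma^2U^2\delta .
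\end{equation}
Then $\log N\le L=\delta^{2\alpha-1}$, and the hypothesis of Theorem \ref{core} gives
\begin{equation}\label{small}
L^5(1+\lambda/\Gamma)\kappa\le1 .
\end{equation}

Put $u^\delta=KP\omega^N$ and $v=u^\delta-\bu$. The difference of the nonlinear terms in \eqref{ito1} and \eqref{weakmf} is $F+E$, where
\[
F(\varphi)=\cN(P\omega^N,P\omega^N;\varphi)-\cN(\bo,\bo;\varphi),\qquad E(\varphi)=\frac1N\sum_i\xi_ib_i\cdot\nabla\varphi(X_i)-\la\omega^N,P(u^\delta\cdot\nabla\varphi)\ra .
\]
The finite-energy part $R$ of the error is defined by $R_0=P(\omega^N_0-\omega_0)$ and, for $\varphi\in V$,
\begin{equation}\label{R}
\dd\la R,\varphi\ra=\big[-\nu(R,\varphi)_V-\lambda\la R,\HH\varphi\ra+F(\varphi)\big]\dd t+\sum_k\la R,\cL_k\varphi\ra\circ\dd W^k+\dd\cM^b(P\varphi).
\end{equation}
After the transformation of Section \ref{s24}, this is a pathwise linear parabolic equation. Its source lies in $L^2_tV^*$, and it has finitely many jumps in $L^2$. So it has a unique neutral adapted solution, which lies in $L^2_tH^1$ and is c\`adl\`ag in $L^2$.

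The rough part is $Z=\omega^N-\bo-R$. If $\varphi$ is admissible and $\cD\varphi=A\varphi$, then \eqref{ito1}, \eqref{weakmf} and \eqref{R} give
\begin{equation}\label{dual}
\la Z_r,\varphi_r\ra=\la\omega^N_0-\omega_0,(1-P)\varphi_0\ra+\cM^c_r(\varphi)+\cM^b_r((1-P)\varphi)+\int_0^rE_s(\varphi_s)\,\dd s .
\end{equation}
We also write
\begin{equation}\label{split}
P\omega^N=\bo+PR+z,\qquad z=PZ+P\bo-\bo,\qquad\text{so that}\quad v=KPR+Kz .
\end{equation}

Let $\theta$ be the minimum of $T$ and the first time $t$ at which one of the inequalities
\begin{equation}\label{boot}
\|P\mu_t\|_\infty<\Theta,\qquad \mu_t(\bar D)<M,\qquad \|R_t\|_{-1}+\|v\|_{L^2(0,t;L^\infty)}<L^3\kappa
\end{equation}
fails. We shall improve all three bounds on $[0,\theta]$. For $\Lambda\ge1$, let
\[
\cW=\{[\Psi]_\alpha\le\Lambda,\ \Gamma_\lambda\le\Lambda\Gamma,\ U_\lambda\le\Lambda U\}\in\mathcal G_0 .
\]
Its probability tends to one as $\Lambda\to\infty$, uniformly in $N$. We fix $\Lambda$ and allow constants to depend on it. An event is called \emph{negligible} if its probability is at most $N^Ce^{-L/4}$. We use a grid of mesh at most $N^{-20}$ in $(0,T]\times\bar D$, whose times include $T$.

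For each $x$, $P\mu_0(x)$ is a sum of bounded independent variables, with bounded total mean and variance. Applying \eqref{free} on the grid gives $\|P\mu_0\|_\infty\lesssim L$ outside a negligible event, which we discard. A birth changes $\|P\mu\|_\infty$ and $N\mu(\bar D)$ by at most a constant. Hence, up to and including time $\theta$,
\begin{equation}\label{dens}
\|P\mu_t\|_\infty\lesssim\Theta,\qquad \mu_t(B(x,\delta))\lesssim\Theta\delta^2,\qquad \mu_t(\bar D)\lesssim M .
\end{equation}
In particular, a disc of radius $\delta$ contains at most $C\Theta$ vortices.

\subsection{The singular interaction}

\begin{lemma}\label{repl}
For $t\le\theta$ and all $x$,
\begin{equation}\label{r1}
\|u^N_t-u^\delta_t\|_p\lesssim L\Theta\delta,\qquad \int_{\partial D\cap B(x,\delta)}|u^N_t-u^\delta_t|\,\dd S\lesssim L\Theta\delta^2 .
\end{equation}
Consequently, on $\cW$,
\begin{equation}\label{flux}
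\beta_t(B(x,\delta))\lesssim\delta h_t,\qquad\text{where}\quad \|h\|_{L^2(0,\theta)}\lesssim\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{kx} and Lemma \ref{mor},
\begin{equation}\label{pt}
|u^N(y)-u^\delta(y)|\lesssim L\Theta\delta+\frac1N\sum_{j:\,|y-X_j|\le\delta}|K(y,X_j)| .
\end{equation}
The sum has at most $C\Theta$ terms, and there are at most $C\Theta N$ vortices in total. By H\"older's inequality, the $p$-th power of the last term has integral at most $CN^{-p}\Theta^{p-1}\cdot\Theta N\cdot\delta^{2-p}=C(\Theta\delta)^p$. This is the first bound in \eqref{r1}. The second follows from \eqref{pt} and \eqref{K3}. Thus the first bound in \eqref{flux} holds with
\[
h_t=\lambda\big(\|\bu_t\|_{L^\infty(\partial D)}+\|v_t\|_\infty+L\Theta\delta\big),
\]
and the second follows from \eqref{boot} and \eqref{small}.
\end{proof}

A \emph{window} is an interval $[k\delta^2,(k+1)\delta^2]\cap[0,\theta]$. Let $e_i=|b_i-u^\delta(X_i)|$.

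\begin{lemma}\label{enc}
Outside a negligible event, for every window $I$ and every vortex $i$,
\[
\operatorname{osc}_IX_i\lesssim L\delta,\qquad \int_Ie_i\,\dd t\lesssim L^3\Theta\delta^3 .
\]
The oscillation is taken over the part of $I$ in which the vortex exists.
\end{lemma}

\begin{proof}
Choose $\mathsf d\in C^\infty(\bar D)$ that is positive in $D$, with $\mathsf d=0$ and $\nabla\mathsf d=-\bn$ on $\partial D$. At most $N^2$ vortices exist up to time $\theta$. The martingale parts of $X_i$, $\mathsf d(X_i)$ and $|X_i-X_j|$ have brackets with bounded time derivative. By \eqref{free}, outside a negligible event, they all oscillate by at most $CL\delta$ on every window. The rest of the proof is pathwise.

Let $I'$ be an initial segment of $I$ on which $\max_i\int_{I'}|b_i|\,\dd t\le\delta$. In It\^o's formula for $\mathsf d(X_i)\ge0$, the reflection term is $\dd\ell_i$, which is carried by the zeros of $\mathsf d(X_i)$. By Skorokhod's lemma, the increment of $\ell_i$ on $I'$ is at most the oscillation of the other terms. It is therefore at most $CL\delta$, and \eqref{ps} gives $\operatorname{osc}_{I'}X_i\lesssim L\delta$.

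Next, apply It\^o's formula to $|X_i-X_j|$ while both vortices exist. The individual noises contribute $2\nu|X_i-X_j|^{-1}\dd t$. The second-order term of the environmental noise is nonnegative, by convexity. All other terms have just been bounded by $CL\delta$. Hence
\begin{equation}\label{pair}
\int_{I'}\frac{\dd t}{|X_i-X_j|}\lesssim L\delta .
\end{equation}
A vortex that comes within $\delta$ of $X_i$ during $I'$ is within $CL\delta$ of $X_i$ at the end of $I'$. By \eqref{dens}, there are at most $CL^2\Theta$ such vortices. So the near field
\[
s_i=\frac1N\sum_{j\ne i}\frac{\mathbf 1_{\{|X_i-X_j|\le\delta\}}}{|X_i-X_j|}
\]
satisfies $\int_{I'}s_i\,\dd t\lesssim L^3\Theta\delta^3$.

By Lemma \ref{mor} and \eqref{kx}, we have $|b_i|\lesssim\Theta+s_i$ and $e_i\lesssim L\Theta\delta+s_i$. The first bound and \eqref{small} give
\[
\int_{I'}|b_i|\,\dd t\le C(\Theta\delta^2+L^3\Theta\delta^3)\le\delta/2 .
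\]
These integrals depend continuously on the right endpoint of $I'$, so we may take $I'=I$. The bound for $e_i$ then completes the proof.
\end{proof}

\subsection{The two parts of the error}

\begin{lemma}\label{rough}
On $\cW$, outside a negligible event, $\sup_{r\le\theta}\|Kz_r\|_\infty\lesssim\kappa$.
\end{lemma}

\begin{proof}
Fix a grid point $(t,x)$, let $\varphi$ be given by Lemma \ref{back}, and write $\vs=\delta^2+t-s$. By \eqref{b1} and Agmon's inequality,
\begin{equation}\label{phi}
\|\nabla\varphi_s\|_{H^j}\lesssim L^2\vs^{-(j+1)/2}\quad(j=0,1,2),\qquad \|\nabla\varphi_s\|_\infty\lesssim L^2\vs^{-1}.
\end{equation}
Let $\psi_s=(1-P)\varphi_s$. Since $\varphi_s$ satisfies the Neumann condition,
\begin{equation}\label{psi}
\|\psi_s\|_2+\delta\|\psi_s\|_\infty+\delta^2\|\psi_s\|_{H^2}\lesssim\delta^2\|\Delta\varphi_s\|_2\lesssim L^2\delta^2\vs^{-1}.
\end{equation}
We bound the terms of \eqref{dual} for $r\le t\wedge\theta$.

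\emph{Step 1: the initial term and the martingales.}
The initial term is a sum of independent variables of size $O(L^2\delta)$. Its mean is $O(L^2/N)$ and its variance is $O(L^4\delta^2)$. By \eqref{qv}, \eqref{amal} and \eqref{phi},
\[
\la\cM^c(\varphi)\ra_r\lesssim\delta^2\Theta L^4\int_0^t\vs^{-1}\dd s\lesssim L^5\Theta\delta^2 .
\]
By \eqref{flux}, the inequality \eqref{amal} applies to $\beta_s$ with $Ch_s/\delta$ in place of $\Theta$. With \eqref{psi} and the Cauchy--Schwarz inequality, this gives
\[
\la\cM^b(\psi)\ra_r\lesssim L^4\delta^5\int_0^rh_s\vs^{-2}\dd s\lesssim L^4\Gamma\delta^2 .
\]
The jumps of $\cM^b(\psi)$ are $O(L^2\delta)$. We apply \eqref{free} in the filtration $(\mathcal G_t)$, and conditionally on $W$ for the initial term. Outside a negligible event, all three terms are $O(\kappa)$, for all grid points and all $r\le t\wedge\theta$.

\emph{Step 2: the term $E$.}
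We split it as
\begin{align*}
E(\varphi)={}&\frac1N\sum_i\xi_i\big(b_i-u^\delta(X_i)\big)\cdot\nabla\varphi(X_i)+\la\omega^N,u^\delta\cdot(1-P)\nabla\varphi\ra\\
&+\iint P_{\delta^2}(y,y')\big(u^\delta(y)-u^\delta(y')\big)\cdot\nabla\varphi(y')\,\dd y'\,\omega^N(\dd y).
\end{align*}
On a window, $\vs$ varies by at most a factor two. By Lemma \ref{enc}, the time integral of the first term is therefore at most $CM\cdot L^3\Theta\delta\cdot L^2\log N\lesssim\kappa$.

For the second term, \eqref{K2} gives $\|u^\delta\|_\infty\lesssim\sqrt{M\Theta}$. Also $\|(1-P)f\|_2+\delta^2\|Pf\|_{H^2}\lesssim\delta\|f\|_{H^1}$ for all $f\in H^1$. Hence \eqref{amal} yields
\[
\la\mu,|(1-P)\nabla\varphi|\ra\lesssim\sqrt{M\Theta}\,\big(\delta\|\nabla\varphi\|_{H^1}+\delta^2\|\nabla\varphi\|_{H^2}\big).
\]
So the second term is $O(L^2M\Theta\delta\vs^{-1})$. By \eqref{K2} and \eqref{heat}, the third is $O(L^3M\Theta\delta\vs^{-1})$. Both have time integral $O(\kappa)$. We conclude that $|\la Z_r,\varphi_r\ra|\lesssim\kappa$.

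\emph{Step 3: removing the grid.}
Given $r\le\theta$ and $x'\in\bar D$, choose a grid point with $0\le t-r\le N^{-20}$ and $|x-x'|\le N^{-20}$. By \eqref{K1}, \eqref{heat} and \eqref{b2}, we have $\|\nabla(\varphi_r-k_{x'})\|_{H^1}\lesssim N^{-2}$. By the definition of $Z$, together with \eqref{e1}, \eqref{Pm}, \eqref{boot} and \eqref{dens}, we have $|\la Z_r,f\ra|\lesssim M\|\nabla f\|_{H^1}$ for all $f\in H^2$. Thus $|KPZ_r(x')|=|\la Z_r,k_{x'}\ra|\lesssim\kappa$.

Finally, take $q=1/\eps$. By \eqref{kx}, H\"older's inequality and \eqref{e1},
\[
\|K(P\bo-\bo)\|_\infty\lesssim\delta^{1-2/q}\|\bo\|_q\lesssim L\Gamma\delta\le\kappa .\qedhere
\]
\end{proof}

\begin{lemma}\label{energy}
Let $\theta'=\theta\wedge\inf\{t:\|Kz_t\|_\infty>L\kappa\}$. Then
\[
\sup_{t\le\theta'}\|R_t\|_{-1}^2+\int_0^{\theta'}\|R_t\|_2^2\,\dd t=\OP(L^2\kappa^2).
\]
\end{lemma}

\begin{proof}
We work in the filtration $(\mathcal F_t)$. Let $\Phi=JR$, $\mathsf a=\|R\|_{-1}$ and $\mathsf b=\|R\|_2$. The operator $P$ is a contraction for both norms. So \eqref{ell} gives
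\[
\|KPR\|_4+\|\nabla\Phi\|_4\lesssim\sqrt{\mathsf{ab}},\qquad \|\nabla\Phi\|_{H^1}\lesssim\mathsf b .
\]
Insert \eqref{split} into $F(\Phi)$. We use the first bound of Lemma \ref{tri} for the three terms without $z$, and \eqref{tri2} for the others. For $t<\theta'$, this gives
\[
|F(\Phi)|\lesssim\|\bu\|_4\mathsf a^{1/2}\mathsf b^{3/2}+\|\bo\|_2\mathsf{ab}+\mathsf{ab}^2+L\kappa\big(\|\bo\|_2+\mathsf b+L\kappa\big)\mathsf b .
\]
By \eqref{boot} and \eqref{small}, the coefficient $\mathsf a+L\kappa$ of $\mathsf b^2$ is at most $2L^{-2}$.

Now apply It\^o's formula to $\mathsf a^2$ in \eqref{R}. The linear terms contribute $-2\nu\mathsf b^2-2\lambda\|\HH\Phi\|_V^2$. By Lemma \ref{noise}, the environmental noise contributes at most $C\mathsf{ab}$ to the drift. By \eqref{Pm}, the sum of squared jumps has compensator at most $CL\delta^2\beta_t(\partial D)\,\dd t$. By Young's inequality, up to time $\theta'$,
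\[
\dd\mathsf a^2+\nu\mathsf b^2\dd t\le C\Big[\big(1+\|\bu\|_4^4+\|\bo\|_2^2\big)\big(\mathsf a^2+L^2\kappa^2\big)+L\delta^2\beta_t(\partial D)\Big]\dd t+\dd\cM
\]
for a local martingale $\cM$. Independence and \eqref{Pm} give $\mathbb E\|R_0\|_{-1}^2\lesssim L\delta^2$. Since \eqref{flux} holds for every $\Lambda$, we also have $\int_0^\theta\beta_t(\partial D)\dd t=\OP(\Gamma)$. The claim follows from \eqref{e1} and Lemma \ref{gron}.
\end{proof}

\subsection{The number of vortices}

\begin{lemma}\label{count}
On $\cW$, outside a negligible event, for all $r\le\theta$,
\[
\mu_r(\bar D)\lesssim\Gamma,\qquad \|P\mu_r\|_\infty\lesssim L^{-1/2}\Theta .
\]
\end{lemma}

\begin{proof}
Take $\varphi=1$ in \eqref{ito2}. By \eqref{flux}, the integrated drift is $O(\Gamma)$ and the bracket is $O(\Gamma/N)$. So \eqref{free} gives the first bound.

For the second, fix a grid point $(t,x)$. Set $t_0=(t-(LU)^{-2})^+$ and $\vs=\delta^2+t-s$. For $t_0\le r\le t\wedge\theta$, apply \eqref{ito2} on $[t_0,r]$ to the admissible function
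\[
\varphi_s(y)=P_\vs(x,\Psi_{s,t}(y)).
\]
Let $x_s=\Psi_{s,t}^{-1}(x)$ and $\mathsf g_s(y)=\vs^{-1}e^{-c|y-x_s|^2/\vs}$, with $c$ small. Since $\|\Psi_{s,t}-\mathrm{id}\|_{C^2}\lesssim(t-s)^\alpha$, the bounds \eqref{heat} give
\[
\varphi_s\lesssim\mathsf g_s,\qquad |\nabla\varphi_s|\lesssim\vs^{-1/2}\mathsf g_s,\qquad |(\cD+\nu\Delta)\varphi_s|\lesssim\vs^{\alpha-1}\mathsf g_s .
\]
By Lemma \ref{mor}, $\la\mu_s,\mathsf g_s\ra\lesssim\Theta$. Since $\beta_s$ is carried by a smooth curve, \eqref{flux} gives $\la\beta_s,\mathsf g_s\ra\lesssim h_s\vs^{-1/2}$.

\emph{The initial value.} If $t_0>0$, then $\la\mu_{t_0},\varphi_{t_0}\ra\lesssim M(LU)^2=\Theta/L$. If $t_0=0$, then this term is at most $C\|P\mu_0\|_\infty\lesssim L$.

\emph{The linear terms.} They contribute at most
\[
C\int_{t_0}^r\big(\Theta\vs^{\alpha-1}+h_s\vs^{-1/2}\big)\dd s\lesssim\Theta L^{-2\alpha}+\Gamma\sqrt{\log N}\lesssim L^{-1/2}\Theta .
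\]

\emph{The interaction.} We have $|b_i|\le\Lambda U+\|v\|_\infty+e_i$. The first two terms contribute at most
\[
C\Theta\int_{t_0}^r(U+\|v_s\|_\infty)\vs^{-1/2}\dd s\lesssim\Theta(L^{-1}+L^4\kappa)\lesssim\Theta/L .
\]
For the third, let $I$ be the intersection of a window with $[t_0,r]$, and let $s'$ be its right endpoint. During $I$, both $X_i$ and $x_s$ move by at most $CL\delta$. Hence, with $\vs$ evaluated at $s'$,
\[
\frac1N\sum_i\sup_{s\in I}|\nabla\varphi_s(X_i(s))|\lesssim\vs^{-3/2}\int e^{-c'|y-x_{s'}|^2/(L^2\vs)}\mu_{s'}(\dd y)\lesssim L^2\Theta\vs^{-1/2}.
\]
We multiply by the bound of Lemma \ref{enc} and sum over windows. The result is $O(L^5\Theta^2\delta)$, which is $O(\Theta/L)$ by \eqref{small}.

\emph{The martingales.} Their jumps are bounded by a constant. By \eqref{qv}, their brackets are at most
\[
C\delta^2\int_{t_0}^r\big(\Theta\vs^{-2}+h_s\vs^{-3/2}\big)\dd s\lesssim\Theta+\Gamma .
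\]
By \eqref{free}, they are $O(L\sqrt\Theta)$ outside a negligible event, and $L\sqrt\Theta\le\Theta/L$.

Altogether, $\la\mu_r,\varphi_r\ra\lesssim L^{-1/2}\Theta$. For general $(r,x')$, choose a grid point as in Lemma \ref{rough}. Then $\|\varphi_r-P_{\delta^2}(x',\cdot)\|_\infty\lesssim N^{-2}$, and the proof is complete.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{core}]
We work on $\cW$, outside an event whose probability tends to zero. By Lemma \ref{rough}, $\theta'=\theta$. By \eqref{split} and \eqref{kx},
\[
\|v\|_\infty\lesssim\sqrt{\log N}\,\|R\|_2+\|Kz\|_\infty .
\]
So Lemmas \ref{rough}, \ref{energy} and \ref{count} show that \eqref{boot} holds on $[0,\theta]$ with its right-hand sides halved. By right continuity, $\theta=T$.

Note that $\|v\|_2\lesssim\|R\|_{-1}+\|Kz\|_\infty$. By Lemmas \ref{repl} and \ref{enc}, the three quantities in the theorem are therefore at most $CL^3\kappa=CN^{14\eps}\Gamma^2U^2\delta$. Since $\Lambda$ can be taken large and $\eps$ small, the theorem follows.
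\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Well-posedness is given by Propositions \ref{p1} and \ref{wp}. By \eqref{e2}, Theorem \ref{core} applies with $\Gamma=\lambda^{1+\eps}$ and $U=\lambda^{1/2+\eps}$ when $\eps$ is small. It gives
\[
\sup_{t\le T}\|u^N_t-\bu_t\|_p=\OP(\lambda^{3+4\eps}N^{-1/2+\eps}).
\]
Since $a<1/7$, this is $\OP(\lambda^{-1/2})$ for small $\eps$. We conclude by \eqref{e3} and the identity $\la\omega^N-\bo,\varphi\ra=\int(u^N-\bu)\cdot\nabla^\perp\varphi$ for $\varphi\in C_c^\infty(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{p2}, we may take $\Gamma=U=N^\eps$ in Theorem \ref{core}, for any small $\eps$. The three quantities in that theorem, multiplied by $\lambda$, then tend to zero in probability. The velocity estimate now follows from Proposition \ref{p2}. Since $u=0$ on $\partial D$, the trace theorem gives
\[
\int_0^T\beta_t(\partial D)\,\dd t\le C\lambda\|\bu-u\|_{L^2_tH^1}+\lambda\int_0^T\|u^N-\bu\|_{L^1(\partial D)}\dd t\le C'
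\]
with probability tending to one. By \eqref{ito2} with $\varphi=1$ and \eqref{free}, the ratio $n(T)/N=\mu_T(\bar D)$ is then also bounded by a constant with probability tending to one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{core} and Proposition \ref{p2},
\[
\max_i\int_0^T|b_i-u(X_i)|\,\dd t=\OP(N^{-a+\eps/2}).
\]
For $x\in\partial D$ and $y\in\bar D$, we have $(y-x)\cdot\bn(x)\le C|x-y|^2$. Hence
\[
\dd|X_i-Y_i|^2\le2|X_i-Y_i|\,|b_i-u(X_i)|\,\dd t+C|X_i-Y_i|^2\big(\|\nabla u\|_\infty\dd t+\dd\ell_i+\dd\ell_i'\big).
\]
It\^o's formula for $\mathsf d(X_i)$ and $\mathsf d(Y_i)$, with the Gaussian tail bound for their martingale parts, gives $\max_{i\le n(0)}(\ell_i(T)+\ell_i'(T))=\OP(\sqrt{\log N})$. Since $\nabla u\in L^2_tL^\infty$, Gronwall's lemma concludes the proof.
\end{proof}

\section{Stochastic Navier--Stokes equation with a no-slip wall}\label{s5}

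\begin{proof}[Proof of Proposition \ref{p1}]
The proof has five steps. The letter $\cM$ denotes a local martingale that may change from line to line.

\emph{Step 1: well-posedness of \eqref{mf}.}
For $\tilde\omega_t=\bo_t\circ\Psi_t$, equation \eqref{weakmf} is equivalent to the pathwise problem
\[
\la\partial_t\tilde\omega,\varphi\ra=-\nu\int_D\nabla\tilde\omega\cdot\tilde g_t\nabla\varphi+\int_D\tilde\omega\,\tilde u\cdot\nabla\varphi-\lambda\int_{\partial D}(\tilde u\cdot\bt)\varphi\,\dd S .
\]
The matrix $\tilde g_t$ is uniformly elliptic. The field $\tilde u=\nabla^\perp[G(\tilde\omega\circ\Psi_t^{-1})\circ\Psi_t]$ is divergence free and tangent to $\partial D$, and $\|\tilde u\|_{H^1}\le C\|\tilde\omega\|_2$. In this step only, constants depend on the path of $W$.

Testing with $\tilde\omega$ cancels the transport term and gives $\frac{\dd}{\dd t}\|\tilde\omega\|_2^2+c\|\nabla\tilde\omega\|_2^2\le C\lambda^2\|\tilde\omega\|_2^2$. For the difference $\zeta$ of two solutions, the only additional term is bounded by $C\|\tilde\omega\|_4\|\zeta\|_2\|\nabla\zeta\|_2$. Galerkin's method and Gronwall's lemma give a unique solution in $C_tL^2\cap L^2_tH^1$, and it is adapted.

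Let $j\in C^2(\mathbb R)$ have bounded second derivative. Testing with $j'(\tilde\omega)$ and changing variables back, we find
\begin{equation}\label{ren}
\frac{\dd}{\dd t}\int_Dj(\bo)+\nu\int_Dj''(\bo)|\nabla\bo|^2=-\lambda\int_{\partial D}(\bu\cdot\bt)j'(\bo)\,\dd S .
\end{equation}

\emph{Step 2: energy.}
By \eqref{ren} and \eqref{slip},
\[
\frac12\frac{\dd}{\dd t}\|\bo\|_2^2=-\nu\|\nabla\bo\|_2^2-\lambda\la\bo,\HH\bo\ra .
\]
In It\^o's formula for $\|\bu\|_2^2=\|\bo\|_{V_0^*}^2$, the drift of \eqref{weakmf} is tested with $G\bo$. We have
\[
\HH G\bo=0,\qquad \cN(\bo,\bo;G\bo)=0,\qquad (\bo,G\bo)_V=\|\bo\|_2^2-\la\bo,\HH\bo\ra .
\]
So the boundary terms cancel in the sum $\|\bu\|_2^2+\frac\nu\lambda\|\bo\|_2^2$. With Lemma \ref{noise}, we obtain
\[
\dd\Big(\|\bu\|_2^2+\frac\nu\lambda\|\bo\|_2^2\Big)+\Big(\nu\|\bo\|_2^2+\frac{2\nu^2}\lambda\|\nabla\bo\|_2^2\Big)\dd t\le C\|\bu\|_2^2\,\dd t+\dd\cM .
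\]
By Lemma \ref{gron},
\begin{equation}\label{lyap}
\sup_{t\le T}\big(\|\bu\|_2^2+\lambda^{-1}\|\bo\|_2^2\big)+\int_0^T\big(\|\bo\|_2^2+\lambda^{-1}\|\nabla\bo\|_2^2\big)\dd t=\OP(1).
\end{equation}
Together with \eqref{ell}, this proves the first part of \eqref{e1}.

\emph{Step 3: $L^q$ bounds.}
By the $W^{1,1}$ trace inequality, for convex $j$ the right-hand side of \eqref{ren} is at most
\[
C\mathsf f\int_D\big(j''(\bo)|\nabla\bo|+|j'(\bo)|\big),\qquad\text{where}\quad \mathsf f=\lambda\|\bu\|_{L^\infty(\partial D)}.
\]
Take $j(0)=j'(0)=0$ and $j''(s)=(|s|\wedge k)^{q-2}$. Then $j''\lesssim j^{1-2/q}$ and $|j'|\lesssim j^{1-1/q}$, uniformly in $k$. By the inequalities of Young and H\"older, $y=(1+\int j(\bo))^{2/q}$ satisfies $y'\lesssim\mathsf f^2+y$. Letting $k\to\infty$ gives the second part of \eqref{e1}.

For every $\vartheta\in(0,1)$, Sobolev embedding and interpolation give
\begin{equation}\label{interp}
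\|Kf\|_\infty\le C_\vartheta\|f\|_2^{1-\vartheta}\|f\|_4^\vartheta .
\end{equation}
Hence
\[
\Gamma_\lambda\lesssim\lambda\|\bo\|_{L^2_tL^2}^{1-\vartheta}(1+\Gamma_\lambda)^\vartheta,\qquad U_\lambda\lesssim\|\bo\|_{L^\infty_tL^2}^{1-\vartheta}(1+\Gamma_\lambda)^\vartheta .
\]
The quantity $\Gamma_\lambda$ is finite, since $\bo\in L^2_tH^1$. Taking $\vartheta$ small and using \eqref{lyap}, we obtain \eqref{e2}.

\emph{Step 4: the slip.}
Let $\mathsf h=\HH J\bo$. It\^o's formula and Young's inequality give
\[
\dd\|\mathsf h\|_V^2+\lambda\|\mathsf h\|_V^2\dd t\le C\Big(\lambda^{-1}\|\nabla\bo\|_2^2+\lambda^{-1}\|\bo\bu\|_2^2+\|\bo\|_2^2\Big)\dd t+\dd\cM .
\]
By \eqref{ell}, $\|\bo\bu\|_2^2\lesssim\|\bu\|_2\|\bo\|_2^2\|\nabla\bo\|_2$. By \eqref{lyap}, the time integral of this product is $\OP(\lambda)$. So Lemma \ref{gron} yields
\begin{equation}\label{sl}
\int_0^T\|\HH J\bo\|_V^2\,\dd t=\OP(\lambda^{-1}).
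\end{equation}

\emph{Step 5: stability and passage to the limit.}
Let $\omega_1,\omega_2$ satisfy Definition \ref{defns}, except that $u_i=K\omega_i$ need not vanish on $\partial D$. Solutions of \eqref{mf} are of this kind, since $\HH=0$ on $V_{00}$. Let $\zeta=\omega_1-\omega_2$, and let $\Upsilon$ be its Riesz representative in $V_{00}$. Then $\Upsilon$ solves \eqref{stokes} with $\psi=G\zeta$. Therefore
\[
\la\zeta,\Delta\Upsilon\ra=(J\zeta,\Delta\Upsilon)_V\le-\|K\zeta\|_2^2+C\|\HH J\zeta\|_V\|K\zeta\|_2 .
\]
The boundary term in \eqref{rey} vanishes for $\Upsilon$. So \eqref{ell} and \eqref{stokes} give
\[
|\cN(\omega_1,\omega_1;\Upsilon)-\cN(\omega_2,\omega_2;\Upsilon)|\lesssim(\|u_1\|_4+\|u_2\|_4)\|K\zeta\|_2^{3/2}\|\zeta\|_{V_{00}^*}^{1/2}.
\]
By It\^o's formula, Lemma \ref{noise} and Young's inequality,
\begin{equation}\label{stab}
\dd\|\zeta\|_{V_{00}^*}^2+\nu\|K\zeta\|_2^2\dd t\le C\Big[\big(1+\|u_1\|_4^4+\|u_2\|_4^4\big)\|\zeta\|_{V_{00}^*}^2+\|\HH J\zeta\|_V^2\Big]\dd t+\dd\cM .
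\end{equation}

For two solutions of \eqref{ns} we have $\HH J\zeta=0$, so Lemma \ref{gron} gives uniqueness. Applied to solutions of \eqref{mf} with two values of $\lambda$, the same lemma and \eqref{sl} show that $\bo$ is Cauchy in probability in $C_tV_{00}^*\cap L^2_tV^*$ as $\lambda\to\infty$. Let $\omega$ be the limit. By \eqref{lyap} and Fatou's lemma, $\omega\in L^2_tL^2$ and $K\omega\in L^\infty_tL^2$. By \eqref{sl}, $K\omega=0$ on $\partial D$. Using \eqref{rey}, we pass to the limit in \eqref{weak} for smooth $\varphi\in V_{00}$, and then extend to all of $V_{00}$ by density. Thus $\omega$ solves \eqref{ns}. A last application of \eqref{stab}, to $\bo$ and $\omega$, gives \eqref{e3}.
\end{proof}

Without noise, a first-order corrector improves the rate in $\lambda$, as in the usual analysis of penalty methods.

\begin{proof}[Proof of Proposition \ref{p2}]
\emph{Step 1: the pressure.}
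The classical theory \cite[Chapter III, \S3]{Tem} gives $u\in L^\infty_tH^2$ and $\dot u=\partial_tu\in L^\infty_tL^2\cap L^2_tH^1_0$. Stokes regularity then gives $u\in L^2_tH^3$, and the pressure $\mathfrak p$ satisfies $\nabla\mathfrak p\in L^\infty_tL^2\cap L^2_tH^1$.

Let $\mathbf P$ be the Leray projection and $\mathbf A$ the Stokes operator. We have
\[
\partial_t\dot u+\nu\mathbf A\dot u=-\mathbf Pf,\qquad f=u\cdot\nabla\dot u+\dot u\cdot\nabla u\in L^2_tL^2 .
\]
The datum $\dot u(0)=\mathbf P(\nu\Delta u_0-u_0\cdot\nabla u_0)$ lies in $H^1\cap\mathbf PL^2$. By \cite{FM}, $\operatorname{Dom}\mathbf A^{1/8}=H^{1/4}\cap\mathbf PL^2$, so that $\|\mathbf Ae^{-\nu t\mathbf A}\dot u(0)\|_2\lesssim t^{-7/8}$. The Duhamel term lies in $L^2_tH^2$ by maximal regularity. Hence $\dot u\in L^1_tH^2$, and
\[
\nabla\partial_t\mathfrak p=(1-\mathbf P)(\nu\Delta\dot u-f)\in L^1_tL^2 .
\]

\emph{Step 2: the corrector.}
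Define $\chi_t\in V$ by $(\chi,\varphi)_V=-\int_D\nabla\mathfrak p\cdot\nabla^\perp\varphi$. The right-hand side vanishes on $V_0$, so $\HH\chi=\chi$. The function $\chi$ is harmonic, with $\partial_\bn\chi=\partial_{\bt}\mathfrak p$. By Step 1,
\[
\chi\in L^\infty_tV,\qquad \partial_t\chi\in L^1_tV,\qquad g:=1+\|\nabla\chi\|_{H^1}\in L^2(0,T).
\]
Testing the momentum equation with $\nabla^\perp\varphi$, for any $\varphi\in V$, gives
\begin{equation}\label{true}
\la\partial_t\omega,\varphi\ra=-\nu(\omega,\varphi)_V+\cN(\omega,\omega;\varphi)+(\chi,\varphi)_V .
\end{equation}

Near the wall, use coordinates $(y,s)$, where $y\in\partial D$ and $s$ is the distance to $\partial D$. Let $\rho(s)$ be a cutoff equal to one near $s=0$, and set
\[
\mathcal Ef(y,s)=f(y,s)+\rho(s)\big(f(y,s)-f(y,2s)\big).
\]
The operator $\mathcal E$ is bounded on $V$ and on $H^2/\mathbb R$. It preserves traces, and $\partial_\bn\mathcal Ef=0$ for $f\in H^2$. In particular $\HH\mathcal E\chi=\chi$.

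\emph{Step 3: the energy estimate.}
Let $\zeta=\bo-\omega$ and $\Phi=J\zeta+\lambda^{-1}\mathcal E\chi$. Subtract \eqref{true} from \eqref{weakmf} and use $\HH J\omega=0$. For $\varphi\in V$, this gives
\[
(\partial_t\Phi,\varphi)_V=-\nu(\zeta,\varphi)_V-\lambda(\HH\Phi,\varphi)_V+\cN(\zeta,\bo;\varphi)+\cN(\omega,\zeta;\varphi)+\lambda^{-1}(\mathcal E\partial_t\chi,\varphi)_V .
\]
We take $\varphi=\Phi$, which satisfies the Neumann condition. Note that $\zeta=-\Delta\Phi+\lambda^{-1}\Delta\mathcal E\chi$. With $\mathsf a=\|\Phi\|_V+\lambda^{-1}$ and $\mathsf b=\|\Delta\Phi\|_2+\lambda^{-1}g$, Lemma \ref{tri} yields
\[
\frac12\frac{\dd}{\dd t}\|\Phi\|_V^2+\nu\|\Delta\Phi\|_2^2\lesssim\lambda^{-1}g\,\mathsf b+\|\bu\|_4\mathsf a^{1/2}\mathsf b^{3/2}+\|\omega\|_2\mathsf{ab}+\|\partial_t\chi\|_V\mathsf a^2 .
\]
Since $\bo$ is now deterministic, \eqref{e1} bounds $\int\|\bu\|_4^4$ uniformly in $\lambda$. Also $\|\Phi_0\|_V\lesssim\lambda^{-1}$. The inequalities of Young and Gronwall give
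\[
\sup_{t\le T}\|\zeta\|_{-1}+\|\zeta\|_{L^2_tL^2}\lesssim\lambda^{-1}.
\]
By \eqref{ell}, this is the first claim. Since $u=0$ on $\partial D$, the bounds \eqref{interp} and \eqref{e1} give
\[
\Gamma_\lambda\le\lambda\|\bu-u\|_{L^2_tL^\infty}\lesssim\lambda^\vartheta(1+\Gamma_\lambda)^\vartheta,\qquad U_\lambda\lesssim1+\Gamma_\lambda .
\]
Taking $\vartheta$ small proves the second claim.
\end{proof}

\appendix
\section{Well-posedness of the particle system}\label{app}
We adapt the logarithmic potential argument of \cite{FoM,FGP,SZ} to a reflecting wall.

\begin{proof}[Proof of Proposition \ref{wp}]
\emph{Step 1: a fixed number of vortices, almost every starting point.}
Fix $n$ and the signs. In the definition of $K$, multiply $G_D(x,y)$ by a smooth function of $|x-y|$ that vanishes near zero and equals one for $|x-y|\ge\eps$. The new kernel is smooth on $\bar D\times\bar D$. As a field in $x$, it is divergence free and tangent to $\partial D$.

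The corresponding reflected system has a unique strong solution $X^\eps$ \cite{LS,Sai}. It solves \eqref{ps} up to the first time $t_\eps$ at which two vortices are within distance $\eps$. Its generator is a divergence-form operator with conormal reflection, plus a divergence-free tangent drift. So the uniform law on $D^n$ is invariant. We start $X^\eps$ from this law and apply It\^o's formula, up to time $t\wedge t_\eps$, to
\[
\mathcal V(x)=\sum_{i<j}\log\frac{\operatorname{diam}D}{|x_i-x_j|}\ge0 .
\]

The logarithm is harmonic, and the drift terms involving the $\sigma_k$ are bounded. An interaction term with three distinct indices is at most $C|x_i-x_j|^{-1}|x_i-x_l|^{-1}$, which is integrable.

In a term with two indices, the whole-plane Biot--Savart kernel drops out, since it is orthogonal to $x_i-x_j$. The remainder of $K(x,y)$ is harmonic in $y$ and is $O(|x-y|^{-1})$. By the maximum principle, it is also $O(\operatorname{dist}(x,\partial D)^{-1})$. Such a term is therefore at most $C|x_i-x_j|^{-3/2}\operatorname{dist}(x_i,\partial D)^{-1/2}$, which is integrable.

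For the reflection terms, the occupation formula represents $\dd\ell_i$ as the limit of the measures $\nu r^{-1}\mathbf 1_{\{\operatorname{dist}(X_i,\partial D)<r\}}\dd t$ as $r\to0$. By Fatou's lemma and stationarity, their expectation is at most
\[
C_nt\int_{\partial D}\int_D|x-y|^{-1}\dd y\,\dd S(x)<\infty .
\]
It follows that $\mathbb E\mathcal V(X^\eps_{t\wedge t_\eps})\le C_n(1+t)$, uniformly in $\eps$. Hence $\mathbb P(t_\eps\le t)\to0$ as $\eps\to0$. So there is no collision from almost every starting point.

\emph{Step 2: every starting point.}
Start from any distinct points of $\bar D$. For $s>0$, the law of $X^\eps_s$ is absolutely continuous. Indeed, Girsanov's theorem removes the bounded interaction. Then, conditionally on $W$, the processes $\Psi_s^{-1}(X^\eps_i(s))$ are independent uniformly elliptic reflected diffusions in $D$, and these have transition densities \cite{GM}.

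By the Markov property and Step 1, the probability of a collision is at most $\mathbb P(t_\eps\le s)$. For small $\eps$, this tends to zero as $s\to0$. Absolute continuity also shows that the vortices spend zero time on $\partial D$.

\emph{Step 3: births.}
Set the creation rate to zero whenever a vortex lies on $\partial D$. This concerns only a null set of times. The two new positions in (C) have densities with disjoint supports, up to null sets. They are therefore almost surely distinct from each other and from the existing vortices, which lie in $D$. By Step 2, the system can be constructed uniquely from one birth to the next. By \eqref{K3}, the total creation rate is at most $C\lambda n(t)$. So $n(t)$ is dominated by a linear birth process and does not explode.
\end{proof}

\end{document}
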